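# Sharp mean values in $\mathbb Z[t]$ modulo any monic polynomial, and $p$-adic decoupling for all translation-dilation invariant systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wooley recently proved a sharp mean value theorem of Vinogradov type in $\mathbb Z[t]/(t^2)$. We determine the sharp exponent in $\mathbb Z[t]/(\omega)$ for every monic $\omega$. Once $\omega$ has a triple root, this exponent can exceed the one suggested by square-root cancellation. We deduce the result from a sharp $p$-adic decoupling theorem valid for every translation-dilation invariant system. That theorem also gives the sharp mean value exponent for every such system of monomials. The proof uses entropy and needs no induction on the degree.

## 1. Introduction

### 1.1 The problem and previous results

Let $\omega\in\mathbb Z[t]$ be monic of degree $d\ge1$. Identify $R=\mathbb Z[t]/(\omega)$ with $\mathbb Z^d$ by the basis $1,t,\dots,t^{d-1}$. Let $\varphi_1,\dots,\varphi_k\in R[u]$ have Wronskian $W=\det(\varphi_j^{(i)})_{1\le i,j\le k}$, and consider the following system of equations in $R$:
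$$\sum_{i=1}^s\bigl(\varphi_j(x_i)-\varphi_j(x_{s+i})\bigr)=0\qquad(1\le j\le k).\tag{1}$$

Wooley [W3, Theorem 1.1] proved that if $\omega=t^2$, $W\not\equiv0\pmod t$ and $s\le k(k+1)/2$, then (1) has $O(X^{2s+\varepsilon})$ solutions with all $x_i\in[-X,X]^d$. He suggests that moduli of higher degree should be accessible, but does not propose an exponent. The other sharp results known to me are as follows.

* The case $\omega=t$ is Vinogradov's mean value theorem, due to Wooley [W1] and Bourgain, Demeter and Guth [BDG]. General $\varphi$ and number fields are treated in [W2].
* For $\varphi_j=u^j$, the case $\omega=t^2$ is due to Guo and Zorin-Kranich [GZK].
* For $\varphi_j=u^j$ and any $\omega$, the case $k=2$ falls under the theorem of Guo, Oh, Zhang and Zorin-Kranich on quadratic forms [GOZZ]. The range $s\ge dk(k+1)$ is covered by Parsell, Prendiville and Wooley [PPW].

### 1.2 Arbitrary moduli

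Let $\nu(x)$ be the determinant of multiplication by $W(x)$ on $R$. It is a polynomial in the coordinates of $x$, and we assume that it is not identically zero. For $\omega=t^r$ this is Wooley's hypothesis $W\not\equiv0\pmod t$. Put
$$\mathcal B(X)=\{x\in\mathbb Z^d\cap[-X,X]^d:\nu(x)\neq0\},$$
and let $\Upsilon_s(X)$ count the solutions of (1) with all $x_i\in\mathcal B(X)$. Define
$$E_r(s,k)=\max_{\substack{m,c\in\mathbb Z_{\ge0}\\ m+c\le r}}\Bigl\{m+s(2r-2m-c)-\sum_{j=1}^k j\,(r-jm-c)_+\Bigr\}.\tag{2}$$
Let $E_\omega(s,k)=\sum_iE_{r_i}(s,k)$, where the $r_i$ are the multiplicities of the distinct complex roots of $\omega$.

**Theorem 1.** *(a) For real $s\ge1$, $\varepsilon>0$, $X\ge2$ and all complex weights $\mathfrak a_x$,*
$$\int_{[0,1)^{dk}}\Bigl|\sum_{x\in\mathcal B(X)}\mathfrak a_x\,e(\alpha\cdot\varphi(x))\Bigr|^{2s}d\alpha\ \ll\ X^{E_\omega(s,k)-d+\varepsilon}\sum_x|\mathfrak a_x|^{2s}.$$
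*In particular, $\Upsilon_s(X)\ll X^{E_\omega(s,k)+\varepsilon}$ for all $s\in\mathbb N$.*

*(b) Let $s\in\mathbb N$. If $s\le k(k+1)/2$, or if every $\varphi_j$ has degree at most $k$, then $\Upsilon_s(X)\gg X^{E_\omega(s,k)}$ for large $X$.*

Thus the exponent is sharp for every admissible $\varphi$ throughout Wooley's range of $s$. For $\varphi_j=u^j$ it is sharp for all $s\in\mathbb N$, and no points are excluded from the box. When $s\le k(k+1)/2$ the exponent does not depend on $k$ (Lemma 10), and
$$E_1=s,\qquad E_2=2s,\qquad E_3=\max(3s,\,4s-3),\qquad E_4=\max(4s,\,5s-3,\,6s-9).$$
So the natural guess $X^{rs+\varepsilon}$ for the modulus $t^r$ is false already for $r=k=3$ and $s=4$.

For $\omega=t^2$, only $O(X)$ points of the box have $\nu(x)=0$. Part (a) and the triangle inequality therefore recover Wooley's theorem. For $\omega=t^r$ with $r\ge3$ these points must be excluded: if $\varphi_j=u^{r+j}$, then the ideal $tR$ alone supplies $\gg X^{2s(r-1)}$ solutions.

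### 1.3 General translation-dilation invariant systems

Let $F$ be a field of characteristic zero. A *TDI system* is a space $\mathcal P=\mathcal P_1\oplus\dots\oplus\mathcal P_k\subset F[x_1,\dots,x_d]$ such that $\mathcal P_j$ consists of forms of degree $j$, $\mathcal P_1$ contains all linear forms, and $\partial_i\mathcal P_j\subset\mathcal P_{j-1}$ for $j\ge2$. For linear subspaces $K\subset H\subset F^d$, put
$$U_j(K,H)=\{Q\in\mathcal P_j:\ \partial_wQ\text{ vanishes on }H\text{ for all }w\in K\},$$
$$n_j(K,H)=\dim\mathcal P_j-\dim U_j(K,H),\qquad \kappa(K,H)=\sum_{j=1}^k j\,n_j(K,H).$$
For $2\le q\le2s$, define
$$\gamma_{s,q}(\mathcal P)=\max_{K\subset H\subset F^d}\Bigl\{s\dim K+\Bigl(s-\frac{2s}q\Bigr)\dim H-\kappa(K,H)\Bigr\}.\tag{3}$$
When $F=\mathbb Q_p$, let $D(N)$ be the $\ell^qL^{2s}$ decoupling constant of $\mathcal P$ for cubes of side $p^{-N}$. Its definition is given in §2.

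**Theorem 2.** *For every prime $p$, every TDI system $\mathcal P$ over $\mathbb Q_p$, and all real $2\le q\le 2s$,*
$$p^{N\gamma_{s,q}(\mathcal P)}\le D(N)^{2s}\ll_\varepsilon p^{N(\gamma_{s,q}(\mathcal P)+\varepsilon)}.$$

For a TDI system over $\mathbb Q$, let $J_s(X;\mathcal P)$ count the $x_1,\dots,x_{2s}\in\mathbb Z^d\cap[-X,X]^d$ such that $\sum_{i\le s}(Q(x_i)-Q(x_{s+i}))=0$ for all $Q\in\mathcal P$.

**Corollary 3.** *For every $s\in\mathbb N$ and every prime $p$,*
$$X^{d+\gamma_{s,2s}(\mathcal P)}\ll J_s(X;\mathcal P)\ll X^{d+\gamma_{s,2s}(\mathcal P\otimes\mathbb Q_p)+\varepsilon}.$$
*If $\mathcal P$ is spanned by monomials, then, apart from $\varepsilon$, both exponents equal*
$$\max_{I\subset J\subset\{1,\dots,d\}}\bigl\{d-|J|+s(|I|+|J|)-\kappa_J+\kappa_{J\setminus I}\bigr\},$$
*where $\kappa_J$ is the sum of the degrees of those monomials in $\mathcal P$ that involve only variables indexed by $J$.*

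Over $\mathbb R$, sharp decoupling is known for quadratic systems [GOZZ], for Parsell–Vinogradov systems [GZ], and for monomials whose exponents fill a box truncated by total degree [GZK]. Guo and Zorin-Kranich list arbitrary monomial TDI systems, and general TDI systems, as open problems. They single out $(x,y,x^2,xy,x^3)$ as an example where their method fails. For this example Corollary 3 gives the sharp exponent $\max(2s,\,3s-3,\,4s-9)$.

Theorem 2 solves the $p$-adic form of both problems. We do not treat real decoupling. For a general system over $\mathbb Q$, the two exponents in Corollary 3 agree exactly when the $p$-adic maximum (3) is attained at rational subspaces.

### 1.4 Method and credit

We use the broad–narrow decomposition of Bourgain and Guth [BG], in the form for subvarieties found in [GZ, GZK]. Higher-order tangent spaces enter as in [BDG], and Brascamp–Lieb inequalities with a power loss as in [GOZZ]. The entropy form of Brascamp–Lieb inequalities comes from [CC].

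The new step is in §4. We apply a single entropy inequality to the jets of all orders at once, and then average multiplicatively over scales. This removes the need for lower-degree decoupling and for a separate transversality condition at each order. No earlier mean value or decoupling theorem is used.

## 2. The decoupling constant

In §§2–5, fix $p,\mathcal P,s,q$ as in Theorem 2. Write
$$\gamma=\gamma_{s,q}(\mathcal P),\qquad \mu=\dim\mathcal P,\qquad \kappa=\sum_j j\dim\mathcal P_j.$$
Taking $K=H=0$ shows that $\gamma\ge0$. In these sections $C$ and the constants in $O(\cdot)$ depend only on $s,k,\mu$. Logarithms and entropies are to base $p$, and $0<\varepsilon<1$.

Let $\chi$ be a character of $\mathbb Q_p$ with kernel $\mathbb Z_p$, and let $\Lambda=\mathcal P\cap\mathbb Z_p[x]$. Put $T_\xi Q(y)=Q(\xi+y)-Q(\xi)$. By Taylor's formula, $T_\xi$ is an automorphism of $\mathcal P$. It preserves $\Lambda$ if $\xi\in\mathbb Z_p^d$.

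A *cube of level $b$* is a set $\theta=\xi+p^b\mathbb Z_p^d\subset\mathbb Z_p^d$. Define
$$\Lambda_\theta=\{Q\in\mathcal P:\ Q(\xi+p^by)-Q(\xi)\in\mathbb Z_p[y]\}.$$
This lattice does not depend on the choice of $\xi\in\theta$, and neither does $\chi(Q(\xi))$ for $Q\in\Lambda_\theta$. We have
$$p^{-b}\Lambda\subset\Lambda_\theta\subset p^{-kb}\Lambda,\qquad[\Lambda_\theta:\Lambda]=p^{\kappa b},\qquad \theta'\subset\theta\ \Rightarrow\ \Lambda_{\theta'}\supset\Lambda_\theta.\tag{4}$$

A finitely supported function $f$ on $\mathcal P/\Lambda$ is *$\theta$-adapted* if
$$f(P+Q)=\chi(Q(\xi))f(P)\qquad(P\in\mathcal P,\ Q\in\Lambda_\theta).$$
This is the usual condition that $\hat f$ be supported in the anisotropic box over $\theta$. Let $\|\cdot\|$ denote the $\ell^{2s}$ norm on $\mathcal P/\Lambda$.

A *family of level $N$* consists of a $\theta$-adapted function $f_\theta$ for each cube $\theta$ of level $N$. For a larger cube $\tau$ we put $f_\tau=\sum_{\theta\subset\tau}f_\theta$, which is $\tau$-adapted. We also write
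$$f=f_{\mathbb Z_p^d},\qquad \mathcal N_b=\Bigl(\sum_{\theta\text{ of level }b}\|f_\theta\|^q\Bigr)^{1/q}.$$
The family is *carried by* a set $S$ if $f_\theta=0$ whenever $\theta\cap S=\emptyset$.

Let $D_h(N)$ be the least constant such that $\|f\|\le D_h(N)\mathcal N_N$ for every family of level $N$ carried by an affine subspace of dimension $h$. Then $1\le D_h(N)\le p^{hN}$. The decoupling constant is $D(N)=D_d(N)$.

**Rescaling.** Let $\theta=\xi+p^a\mathbb Z_p^d$. Suppose that all subcubes $\theta'$ of level $a+n$ with $f_{\theta'}\ne0$ meet one affine subspace of dimension $h$. Then
$$\|f_\theta\|\le D_h(n)\Bigl(\sum_{\theta'\subset\theta}\|f_{\theta'}\|^q\Bigr)^{1/q}.\tag{5}$$
Indeed, the functions $\chi(-P(\xi))f_{\theta'}(P)$ are $\Lambda_\theta$-invariant. The isomorphism $\mathcal P/\Lambda_\theta\to\mathcal P/\Lambda$ given by $P\mapsto P(\xi+p^ay)-P(\xi)$ turns them into a family of level $n$, and it scales all norms by the same factor. The case $a=0$ shows that linear subspaces suffice in the definition of $D_h$.

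**The lower bound in Theorem 2.** Fix $K\subset H$. Put $U=\bigoplus_jU_j(K,H)$ and $V=U\cap p^{-kN}\Lambda$. The cubes of level $N$ meeting $H$ have centres $\xi=v+w$, where $w$ runs over $p^{N\dim K}$ points of $K\cap\mathbb Z_p^d$, and $v$ runs over $p^{N(\dim H-\dim K)}$ points of $H\cap\mathbb Z_p^d$. For these cubes take
$$f_\theta(P)=\epsilon_v\,\chi(P(\xi))\,1_{V+\Lambda_\theta}(P),$$
with independent random signs $\epsilon_v$.

The map $T_\xi$ preserves $V$ and $\Lambda$, and sends $\Lambda_\theta$ to $\bigoplus_jp^{-jN}(\Lambda\cap\mathcal P_j)$. Hence $[V+\Lambda_\theta:V+\Lambda]=p^{N\kappa(K,H)}$. On $V+\Lambda$ we have $\chi(P(v+w))=\chi(P(v))$, and so
$$\mathbb E|f(P)|^{2s}\ge\bigl(\mathbb E|f(P)|^2\bigr)^s=p^{Ns(\dim H+\dim K)}.$$
Therefore $\log D(N)^{2s}$ is at least $N$ times the expression in braces in (3).

## 3. A Brascamp–Lieb inequality for jets

Fix $1\le h\le d$. A *frame* is a $d\times h$ matrix $A$ formed by $h$ columns of an element of $GL_d(\mathbb Z_p)$. The frames form a compact set. Every $h$-dimensional subspace $H$ has a frame with $H\cap\mathbb Z_p^d=A\mathbb Z_p^h$. The cubes of level $b$ that meet $H$ then correspond to the residues $y\in(\mathbb Z/p^b)^h$.

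For $0\le l\le k$, let $\pi_{l,\xi}Q$ be the part of $T_\xi Q$ of degree at most $l$. Let $\pi_{*,\xi}Q=\nabla Q(\xi)A\in\mathbb Q_p^h$ be the gradient along $H$. Put
$$\beta=\gamma+\kappa-(2s-2s/q)h.$$

**Lemma 4.** *Let $U\subset\mathcal P$ be any subspace, and let $\rho_l=\max_{\xi\in H}\dim\pi_{l,\xi}U$ for $l\in\{0,\dots,k,*\}$. Then*
$$k\dim U-\sum_{l=1}^{k-1}\rho_l-s\rho_*\le\beta.$$
*In particular, $\beta\ge0$.*

*Proof.* All the maxima are attained at a generic $\xi\in H$. Replacing $U$ by $T_\xi U$, we may assume that they are attained at $0$. Let $U_j\subset\mathcal P_j$ consist of the degree $j$ parts of the elements of $U\cap\ker\pi_{j-1,0}$. Then $\dim U_j=\rho_j-\rho_{j-1}$.

We claim that $\partial_vU_j\subset U_{j-1}$ for $v\in H$ and $j\ge2$. (This is the classical prolongation property of fundamental forms; compare [GH].) The matrix of $\pi_{j-1,\lambda v}|_U$ is polynomial in $\lambda$, and its rank is maximal at $\lambda=0$. By Cramer's rule, any $Q\in U\cap\ker\pi_{j-1,0}$ extends to a formal power series $Q+\lambda Q'+\cdots$ in its kernel, with coefficients in $U$. The coefficient of $\lambda$ shows that $\partial_vQ+Q'$ has no terms of degrees $1,\dots,j-1$. So $-Q'$ lies in $U\cap\ker\pi_{j-2,0}$, and its part of degree $j-1$ is $\partial_v$ of the degree $j$ part of $Q$. This proves the claim.

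Let $K$ be the common kernel in $H$ of the linear forms in $U_1$. Then $\dim K=h-\rho_*$. For $Q\in U_j$, $v\in H$ and $w\in K$, the claim gives
$$(j-1)!\,(\partial_wQ)(v)=\partial_w\partial_v^{j-1}Q=0.$$
Hence $U_j\subset U_j(K,H)$. The left side of the desired inequality is therefore
$$\sum_jj\dim U_j-s\rho_*\le\kappa-\kappa(K,H)+s\dim K-sh\le\beta,$$
by (3). Taking $U=0$ gives $\beta\ge0$. ∎

A *test polynomial* is a polynomial $\Psi\in\mathbb Z_p[y_1,\dots,y_h]$ of degree at most $k\mu$ that has a unit coefficient. A nonempty finite set $Y\subset\mathbb Z_p^h$ is *$(\varepsilon,L)$-broad* if every test polynomial vanishes modulo $p^L$ at no more than $\varepsilon|Y|$ points of $Y$.

We write $\mathbb H$ for Shannon entropy. For $\xi\in\mathbb Z_p^d$, the maps $\pi_{l,\xi}$ can be reduced modulo $p^\Delta$. The reductions depend only on $\xi$ modulo $p^\Delta$.

**Lemma 5.** *Let $\Delta$ be large in terms of $\varepsilon$ and $L$. For every frame $A$, every $(\varepsilon,L)$-broad set $Y$, and every random element $Z$ of $\Lambda/p^\Delta\Lambda$,*
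$$\Phi(Z):=k\,\mathbb H(Z)-\frac1{|Y|}\sum_{\xi\in AY}\Bigl(\sum_{l=1}^{k-1}\mathbb H(\pi_{l,\xi}Z)+s\,\mathbb H(\pi_{*,\xi}Z)\Bigr)\le(\beta+C\varepsilon)\Delta.$$

*Proof.* **Step 1: reduction to subgroups** (compare Christ [C]). The functional $\Phi$ is continuous and translation invariant. So it has a maximiser $Z$ whose support contains $0$. Let $Z'$ be an independent copy, and let $S=Z+Z'$. For any homomorphism $\pi$,
$$2\,\mathbb H(\pi Z)=\mathbb H(\pi S,\pi Z')\ge\mathbb H(\pi S)+\mathbb H(\pi Z'\mid S),$$
with equality when $\pi$ is the identity. Each conditional law of $Z'$ given $S$ has $\Phi\le\max\Phi$. Hence $2\max\Phi\le\Phi(S)+\max\Phi$, so $S$ is also a maximiser.

On iterating, the laws converge to the uniform law on the subgroup $\mathcal G$ generated by the support of $Z$. We may therefore assume that $Z$ is uniform on $\mathcal G$.

**Step 2: uniform minors.** Let $Q_1,\dots,Q_\mu$ be a basis of $\Lambda$. For $i\le\mu$ and $l\in\{1,\dots,k-1,*\}$, let $M_l^i(y)$ be the matrix whose columns are the coefficient vectors of $\pi_{l,Ay}Q_1,\dots,\pi_{l,Ay}Q_i$. Its minors lie in $\mathbb Z_p[y]$ and have degree at most $k\mu$. By Lemma 4, there are integers $\rho_l^i$ with
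$$ki-\sum_{l=1}^{k-1}\rho_l^i-s\rho_*^i\le\beta\tag{6}$$
such that $M_l^i$ has a nonzero minor of size $\rho_l^i$. (The empty minor is $1$.)

The same integers and the same minors serve for all nearby frames and bases. By compactness there is $L_0$, independent of the frame and the basis, such that we can always satisfy (6) with minors that each have a coefficient of valuation at most $L_0$.

By broadness, for all but $k\mu\varepsilon|Y|$ points $y\in Y$, all these minors take values of valuation at most $L_0+L$. Call such points good.

**Step 3: counting.** By the elementary divisor theorem, we can choose the basis so that $\mathcal G$ is generated by the $p^{a_i}Q_i$, where $0\le a_1\le\dots\le a_\mu\le a_{\mu+1}:=\Delta$. Then $\log|\mathcal G|=\sum_i i(a_{i+1}-a_i)$.

Let $y$ be good, and filter $\pi_{l,Ay}\mathcal G$ by divisibility by $p^{a_1},p^{a_2},\dots$. The group $\mathcal G$ contains $p^{a_i}Q_1,\dots,p^{a_i}Q_i$. So the $i$th quotient of the filtration contains a copy of the column span of $M_l^i(y)$ modulo $p^{a_{i+1}-a_i}$. The chosen minor gives
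$$\log|\pi_{l,Ay}\mathcal G|\ge\sum_i\bigl(\rho_l^i(a_{i+1}-a_i)-L_0-L\bigr).$$
The points that are not good cost $O(\varepsilon\Delta)$. By (6) and $\beta\ge0$, we obtain $\Phi(Z)\le\beta\Delta+O(\varepsilon\Delta+L_0+L)$. ∎

## 4. The broad estimate

We shall use Gibbs' inequality. For a finitely valued random variable $Z$ and a function $w\ge0$,
$$\mathbb H(Z)+\mathbb E\log w(Z)\le\log\sum_zw(z),\tag{7}$$
with equality when the law of $Z$ is proportional to $w$.

**Proposition 6.** *Let $\varepsilon,L,\Delta$ be as in Lemma 5, and let $C_0\ge1$. There is $B\ge\Delta$ with the following property. Consider any family of level $N\ge B$ carried by $H=A\mathbb Q_p^h$, and any $(\varepsilon,L)$-broad set $Y$. Put*
$$\Omega_Y=\{P:\ |f(P)|\le p^{2h\Delta}|f_\tau(P)|\text{ for every cube }\tau=Ay+p^\Delta\mathbb Z_p^d\text{ with }y\in Y\}.$$
*Then there is an integer $1\le b\le B$ such that*
$$C_0\|f1_{\Omega_Y}\|^{2s}\le p^{b(\gamma+C\varepsilon)}\mathcal N_b^{2s}.$$

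*Proof.* We may assume that $f1_{\Omega_Y}\neq0$. Let $P\in\mathcal P/\Lambda$ be random, with law proportional to $|f|^{2s}1_{\Omega_Y}$. Then
$$\log\|f1_{\Omega_Y}\|^{2s}=\mathbb H(P)+2s\,\mathbb E\log|f(P)|.\tag{8}$$
Fix representatives for $\Lambda/p^\Delta\Lambda$ that include $0$, and expand $P$ as a finite sum of digit blocks:
$$P=\sum_{n\ge0}p^{-(n+1)\Delta}Z_n.$$
Write $Z_{>n}=(Z_{n+1},Z_{n+2},\dots)$.

In Steps 1–3, fix $\xi\in AY$, the cube $\tau=\xi+p^\Delta\mathbb Z_p^d$, and a level $b=m\Delta\le N$ with $m\ge1$. Define
$$u_l(n)=\mathbb H(\pi_{l,\xi}Z_n\mid Z_{>n}),\qquad g_j(n)=u_j(n)-u_{j-1}(n),$$
with the projections taken modulo $p^\Delta$. These numbers lie in $[0,\mu\Delta]$. Also $u_0(n)=0$ and $u_k(n)=\mathbb H(Z_n\mid Z_{>n})$.

**Step 1: orthogonality.** Let $G_n=\sum|f_\theta|^2$, summed over the cubes $\theta\subset\tau$ of level $n\Delta$. Since $f_\tau(P)\ne0$ almost surely, each $G_n(P)$ is almost surely positive.

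Let $1\le n<m$, and let such a cube $\theta$ contain a point $\eta\in H$. Its subcubes $\theta_z$ of level $(n+1)\Delta$ that meet $H$ have centres $\eta+p^{n\Delta}Az$, with $z$ running over $(\mathbb Z/p^\Delta)^h$. Let $Q=p^{-(n+1)\Delta}Z$ with $Z\in\Lambda$. Since $2n\ge n+1$, Taylor's formula gives
$$Q(\eta+p^{n\Delta}Az)\equiv Q(\eta)+p^{-\Delta}(\pi_{*,\xi}Z)\cdot z\pmod{\mathbb Z_p}.$$
By (4) we have $Q\in\Lambda_{\theta_z}$. So for every $P'$,
$$|f_\theta(P'+Q)|=\Bigl|\sum_z\chi\bigl(p^{-\Delta}(\pi_{*,\xi}Z)\cdot z\bigr)f_{\theta_z}(P')\Bigr|.$$

Thus, once $Z_{>n}$ is given, $G_{n+1}(P)$ is fixed and $G_n(P)$ is a function of $\pi_{*,\xi}Z_n\in(\mathbb Z/p^\Delta)^h$. By Parseval's identity, this function has sum $p^{h\Delta}G_{n+1}(P)$. Applying (7) conditionally, we get
$$u_*(n)+\mathbb E\log G_n(P)\le h\Delta+\mathbb E\log G_{n+1}(P).$$
Now sum over $n$. Since $|f|^2\le p^{4h\Delta}G_1$ on $\Omega_Y$ and $u_*(0)\le h\Delta$, we obtain
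$$2\,\mathbb E\log|f(P)|\le4h\Delta+hb-\sum_{0\le n<m}u_*(n)+\mathbb E\log G_m(P).\tag{9}$$

**Step 2: a random cube.** Given $P$, choose a cube $\Theta\subset\tau$ of level $b$ with probability $|f_\Theta(P)|^2/G_m(P)$. Let $\bar P$ be the class of $P$ modulo $\Lambda_\Theta$. Then
$$\mathbb E\log G_m(P)=2\,\mathbb E\log|f_\Theta(P)|+\mathbb H(\Theta\mid P),$$
$$\mathbb H(P)+\mathbb H(\Theta\mid P)=\mathbb H(\Theta)+\mathbb H(\bar P\mid\Theta)+\mathbb H(P\mid\bar P,\Theta).$$
The function $|f_\theta|$ is constant on cosets of $\Lambda_\theta$, and each coset has $p^{\kappa b}$ elements. So (7) gives
$$\mathbb H(\bar P\mid\Theta)+2s\,\mathbb E\log|f_\Theta(P)|\le2s\,\mathbb E\log\|f_\Theta\|-\kappa b,$$
$$\mathbb H(\Theta)+q\,\mathbb E\log\|f_\Theta\|\le q\log\mathcal N_b.$$
Combine these four relations, using $\mathbb H(\Theta\mid P)\le\mathbb H(\Theta)\le hb$, $s\ge1$ and $q\ge2$. The result is
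$$\mathbb H(P)+s\,\mathbb E\log G_m(P)\le2s\log\mathcal N_b+(s-2s/q)hb-\kappa b+\mathbb H(P\mid\bar P,\Theta).\tag{10}$$

**Step 3: the entropy inside a coset.** By the chain rule,
$$\mathbb H(P\mid\bar P,\Theta)=\sum_{n\ge0}\mathbb H(Z_n\mid Z_{>n},\bar P,\Theta).$$
Fix $n$, and put $l=\min(k,\lfloor n/m\rfloor)$. Let $\theta\subset\tau$ have level $b$. Suppose that two values of $P$ have the same $Z_{>n}$ and are congruent modulo $\Lambda_\theta$. Their difference is $Q=p^{-(n+1)\Delta}Z\in\Lambda_\theta$, where $Z\in\Lambda$ is congruent modulo $p^\Delta$ to the difference of their $n$th blocks.

For $\eta\in\theta$ we have $\pi_{l,\eta}Q\in p^{-lb}\Lambda\subset p^{-n\Delta}\Lambda$. Hence $\pi_{l,\xi}Z\equiv\pi_{l,\eta}Z\equiv0\pmod{p^\Delta}$.

It follows that $(Z_{>n},\bar P,\Theta)$ determines $\pi_{l,\xi}Z_n$. The $n$th term of the sum is therefore at most
$$\mathbb H(Z_n\mid Z_{>n},\pi_{l,\xi}Z_n)=u_k(n)-u_l(n)=\sum_{l<j\le k}g_j(n).$$
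For $j\le k$, the condition $j>l$ is equivalent to $n<jm$. Thus
$$\mathbb H(P\mid\bar P,\Theta)\le\sum_{j=1}^k\ \sum_{0\le n<jm}g_j(n).\tag{11}$$

**Step 4: choosing the scale.** For any $m\ge1$, let $\bar g_j(m)$ and $\bar u(m)$ be the averages of $g_j(n)$ and $u_*(n)$ over $0\le n<m$ and $\xi\in AY$. Combining (8)–(11) and averaging over $\xi$, we find for $b=m\Delta\le N$ that
$$\log\|f1_{\Omega_Y}\|^{2s}\le2s\log\mathcal N_b+4sh\Delta+(\gamma-\beta)b+m\Bigl(\sum_jj\,\bar g_j(jm)-s\,\bar u(m)\Bigr).\tag{12}$$
On the other hand, $\sum_jjg_j=ku_k-\sum_{l=1}^{k-1}u_l$. Lemma 5, applied to the conditional laws of $Z_n$ given $Z_{>n}$, therefore yields
$$\sum_jj\,\bar g_j(m)-s\,\bar u(m)\le(\beta+C\varepsilon)\Delta\qquad\text{for every }m\ge1.\tag{13}$$

Let $T=\lceil1/\varepsilon\rceil$. Choose $m=m_0\,2^{i_2}3^{i_3}\cdots k^{i_k}$ at random, with the $i_j$ independent and uniform in $\{0,\dots,T-1\}$. For $j\ge2$, multiplying $m$ by $j$ shifts $i_j$ by one. So the expectations of $\bar g_j(jm)$ and $\bar g_j(m)$ differ by at most $\mu\Delta/T$.

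By (13), for some such $m$ the last bracket in (12) is at most $(\beta+C\varepsilon)\Delta$, with a larger $C$. To finish, take $m_0$ with $\varepsilon m_0\Delta\ge4sh\Delta+\log C_0$, and put $B=m_0(k!)^T\Delta$. ∎

## 5. The upper bound in Theorem 2

We prove by induction on $h$ that
$$D_h(N)^{2s}\ll_\varepsilon p^{N(\gamma+\varepsilon)}\qquad\text{for every }\varepsilon>0.\tag{14}$$
This holds for $h=0$, since $D_0(N)=1$. Let $h\ge1$, and assume (14) for $h-1$. For a frame $A$ and a test polynomial $\Psi$, put
$$\mathcal Z_L(\Psi)=\{Ay:\ y\in\mathbb Z_p^h,\ \Psi(y)\equiv0\bmod p^L\}.$$

**Lemma 7.** *Given $\varepsilon$, there are arbitrarily large $b$ such that the following holds with $L=k\mu b$. For all $A$ and $\Psi$, every family of level $b$ carried by $\mathcal Z_L(\Psi)$ satisfies $\|f\|^{2s}\le p^{b(\gamma+\varepsilon)}\mathcal N_b^{2s}$.*

*Proof.* Write $\delta=k\mu$. Fix $n>v_p(\delta!)$ with $D_{h-1}(n)^{2s}\le p^{n(\gamma+\varepsilon/2)}$, and let $b=Mn$ with $M$ large.

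Suppose that $\Psi(y)\equiv0\pmod{p^L}$. Let $w_j$ be the least valuation of a coefficient of degree $j$ in the polynomial $z\mapsto\Psi(y+z)$. Then $\min_jw_j=0$ and $w_0\ge L$. The function $v(a)=\min_j(w_j+ja)$ on $\mathbb R$ has at most $\delta$ break points. It satisfies $v(a)\le\delta a<L$ for $0\le a<b$.

Call $a\in\{0,n,\dots,b-n\}$ *exceptional* for $y$ if it lies at distance less than $2n$ from a break point. There are at most $4\delta$ exceptional values.

Let $a$ be non-exceptional. Then one index $j\ge1$ attains the minimum throughout $[a-2n,a+2n]$. Hence $w_i+ia\ge v(a)+2n$ for all $i\ne j$. Write $y=\eta+p^az_0$, where $\eta$ is a fixed centre of the level $a$ cube of $\mathbb Z_p^h$ containing $y$. The polynomial
$$\Psi^*(z)=p^{-v(a)}\Psi(\eta+p^az)$$
has integral coefficients, one of which is a unit. So it depends only on this cube. Modulo $p^{2n}$, the polynomial $\Psi^*(z_0+z)$ is a form of degree $j$ in $z$, and this form is nonzero modulo $p$. In particular, $j$ is the degree of $\Psi^*$ modulo $p$.

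Choose, depending only on the cube, a monomial of degree $j$ with a unit coefficient in $\Psi^*$. Differentiate $\Psi^*$ a total of $j-1$ times so that this monomial becomes linear. Let $\ell$ be the part of the result of degree at most one. Then $\ell$ has a linear coefficient of valuation at most $n$, and $\ell(z_0)\equiv0\pmod{p^{2n}}$. So $z_0$ is congruent modulo $p^n$ to a zero of $\ell$.

We have shown that the cube of level $a+n$ containing $Ay$ meets an affine subspace of dimension $h-1$ that depends only on the cube of level $a$ containing $Ay$.

Pick one point $Ay\in\mathcal Z_L(\Psi)$ in each cube of level $b$ that meets this set. Sort these cubes by their sets of exceptional values. There are at most $(M+1)^{4\delta}$ classes. Within a class, apply (5) $M$ times, with constant $D_h(n)\le p^{hn}$ at the exceptional levels and $D_{h-1}(n)$ at the others. This gives
$$\|f\|\le(M+1)^{4\delta}p^{4\delta hn}D_{h-1}(n)^M\mathcal N_b,$$
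which suffices for large $M$. ∎

Now fix $\varepsilon$. Take $b_0$ and $L=k\mu b_0$ from Lemma 7, so large that $I=1+\varepsilon^{-1}hL\ln p$ satisfies $(3I)^{2s}\le p^{\varepsilon b_0}$. Take $\Delta\ge L$ from Lemma 5. Take $B$ from Proposition 6, with $C_0=3^{2s}2^{p^{h\Delta}}$. Consider a family of level $N\ge B$ carried by $H=A\mathbb Q_p^h$.

At a point $P$, let $f^*(P)$ be the maximum of $|f_\sigma(P)|$ over the cubes $\sigma$ of level $L$. Call $\sigma$ *significant* if $|f_\sigma(P)|>p^{-hL}f^*(P)$. Identify the significant cubes with points of $\{0,\dots,p^L-1\}^h$.

As long as the set of remaining significant cubes is nonempty and not $(\varepsilon,L)$-broad, perform the following round.

1. Choose a test polynomial $\Psi_i$ that vanishes modulo $p^L$ on more than an $\varepsilon$-proportion of this set.
2. Let $\mathcal C_i$ consist of the cubes of level $b_0$ that meet $\mathcal Z_L(\Psi_i)$ and belong to no earlier $\mathcal C_{i'}$.
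3. Discard every significant cube contained in a cube of $\mathcal C_i$.

Each round removes more than an $\varepsilon$-proportion, so there are at most $I$ rounds. We make the choices depend only on the set of significant cubes. By (4), they are then constant on cosets of $p^{-L}\Lambda$. Call $P$ *narrow* if no significant cube remains at the end, and *broad* otherwise.

**Narrow points.** At a narrow point,
$$|f(P)|\le f^*(P)+\sum_i\Bigl|\sum_{\theta\in\mathcal C_i}f_\theta(P)\Bigr|.$$
Since $q\le2s$, we have $\|f^*\|\le\mathcal N_L$. If $\theta$ has level $b_0$, then $\Lambda_\theta\subset p^{-L}\Lambda$. So the restriction of $f_\theta$ to a coset of $p^{-L}\Lambda$ is still $\theta$-adapted. Apply Lemma 7 on each coset, and sum over the cosets by Minkowski's inequality. This gives
$$\|f1_{\rm narrow}\|\le\mathcal N_L+I\,p^{b_0(\gamma+\varepsilon)/(2s)}\mathcal N_{b_0}.$$

**Broad points.** At a broad point, every remaining cube $\sigma$ contains a cube $\tau$ of level $\Delta$ with
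$$|f(P)|\le p^{2hL}|f_\sigma(P)|\le p^{2h\Delta}|f_\tau(P)|.$$
So $P\in\Omega_Y$ for some $(\varepsilon,L)$-broad set $Y\subset\{0,\dots,p^\Delta-1\}^h$. There are at most $2^{p^{h\Delta}}$ such sets. Apply Proposition 6 to the one that maximises $\|f1_{\Omega_Y}\|$. For some $1\le b\le B$ we get
$$\bigl(3\|f1_{\rm broad}\|\bigr)^{2s}\le p^{b(\gamma+C\varepsilon)}\mathcal N_b^{2s}.$$

**Conclusion.** The norm $\|f\|$ is at most three times the largest of the three contributions. As $\gamma\ge0$, in each case $\|f\|^{2s}\le p^{b(\gamma+C\varepsilon)}\mathcal N_b^{2s}$ for some $1\le b\le B$. By (5), $\mathcal N_b\le D_h(N-b)\mathcal N_N$. Hence
$$D_h(N)^{2s}\le\max_{1\le b\le B}p^{b(\gamma+C\varepsilon)}D_h(N-b)^{2s}\qquad(N\ge B).$$
Induction on $N$ gives (14), since $\varepsilon$ was arbitrary. This proves Theorem 2. ∎

## 6. Integer points

Let $\mathbf F:\mathbb Z^d\to\mathbb Z^M$ be a polynomial map, and let $(\mathfrak a_x)$ be finitely supported. For a cube $\theta$, put
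$$S_\theta(\alpha)=\sum_{x\in\theta\cap\mathbb Z^d}\mathfrak a_x\,e(\alpha\cdot\mathbf F(x)).$$
Norms of these sums are taken in $L^{2s}([0,1)^M)$.

**Lemma 8.** *Let $\theta=\xi+p^a\mathbb Z_p^d$ with $\xi\in\mathbb Z^d$. Suppose that for each $P\in p^{-kn}\Lambda$ there is $\lambda_P\in\mathbb Q_p^M$ with*
$$\lambda_P\cdot\bigl(\mathbf F(\xi+p^ay)-\mathbf F(\xi)\bigr)\equiv P(y)\pmod{\mathbb Z_p}\qquad(y\in\mathbb Z^d).$$
*Then $\|S_\theta\|\le D(n)\bigl(\sum_{\theta'}\|S_{\theta'}\|^q\bigr)^{1/q}$, where $\theta'$ runs over the subcubes of $\theta$ of level $a+n$.*

*Proof.* Choose $\alpha_P\in\mathbb R^M$ with $e(\alpha_P\cdot v)=\chi(\lambda_P\cdot v)$ for all $v\in\mathbb Z^M$. For fixed $\alpha$, the functions
$$P\mapsto1_{p^{-kn}\Lambda}(P)\sum_{x=\xi+p^ay\in\theta'}\mathfrak a_x\,e(\alpha\cdot\mathbf F(x))\,\chi(P(y))$$
form a family of level $n$. On $p^{-kn}\Lambda$ their moduli are $|S_{\theta'}(\alpha+\alpha_P)|$, and their sum has modulus $|S_\theta(\alpha+\alpha_P)|$. Apply the definition of $D(n)$ and take the $L^{2s}$ norm in $\alpha$. Minkowski's inequality and translation invariance in $\alpha$ finish the proof. ∎

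Since $\mathbb Q_p$ embeds in $\mathbb C$, every TDI system over $\mathbb Q$ satisfies
$$\gamma_{s,q}(\mathcal P)\le\gamma_{s,q}(\mathcal P\otimes\mathbb Q_p)\le\gamma_{s,q}(\mathcal P\otimes\mathbb C).\tag{15}$$

**Proof of Corollary 3.** For the upper bound, let $\mathbf F$ be an integral basis of $\mathcal P$, and let $\mathfrak a$ be the indicator function of the box. Apply Lemma 8 with $\xi=0$, $a=0$, $q=2s$, and $n$ minimal such that $p^n>2X$. Each subcube contains at most one point of the box, so Theorem 2 gives the bound.

For the lower bound, fix rational subspaces $K\subset H$. Write $\mathbb Z^d=L_1\oplus L_2\oplus L_3$, where $L_1=K\cap\mathbb Z^d$ and $L_1\oplus L_2=H\cap\mathbb Z^d$. Consider the points
$$x_i=w_i+v_i+z,\qquad x_{s+i}=w_i'+v_i+z\qquad(1\le i\le s),$$
where $w_i,w_i'\in L_1$, $v_i\in L_2$ and $z\in L_3$ all have size at most a small multiple of $X$.

By translation invariance, $z$ plays no role in the equations. With $z=0$, the equations from $U_j(K,H)$ hold automatically. There remain $n_j(K,H)$ integral forms of each degree $j$, and the vector of their sums over $i\le s$ takes $O(X^{\kappa(K,H)})$ values. By Cauchy–Schwarz, each choice of $z$ and the $v_i$ gives $\gg X^{2s\dim K-\kappa(K,H)}$ solutions. There are $\gg X^{d-\dim H+s(\dim H-\dim K)}$ such choices, and the lower bound follows.

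Now let $\mathcal P$ be spanned by monomials. The number $n_j(K,H)$ is the rank of a matrix depending continuously on bases of $K$ and $H$, so it is lower semicontinuous on complex flags. It is also invariant under invertible diagonal matrices. Act by $\mathrm{diag}(z,z^2,\dots,z^d)$ and let $z\to0$. Echelon bases show that $K\subset H$ converges to a coordinate flag $\mathbb C^I\subset\mathbb C^J$.

So the complex maximum is attained at a coordinate flag, and equality holds throughout (15). Finally, $\kappa(\mathbb C^I,\mathbb C^J)=\kappa_J-\kappa_{J\setminus I}$. ∎

## 7. Proof of Theorem 1

Let $\mathcal P^{(k)}$ be the TDI system over $\mathbb Q$ whose part of degree $j\le k$ consists of the forms $y\mapsto\lambda(y^j)$, where $\lambda$ is a linear functional on $R\otimes\mathbb Q$. The derivative of this form at $v$ in the direction $w$ is $j\lambda(wv^{j-1})$. Taking $v=1$ shows that the form determines $\lambda$. Hence
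$$n_j(K,H)=\dim\operatorname{span}\{wv^{j-1}:w\in K,\ v\in H\}.$$

**Lemma 9.** *Over each of $\mathbb Q$, $\mathbb Q_p$ and $\mathbb C$, we have $d+\gamma_{s,2s}(\mathcal P^{(k)})=E_\omega(s,k)$.*

*Proof.* Write $R\otimes\mathbb C=\bigoplus_i\mathcal A_i$ with $\mathcal A_i\cong\mathbb C[t]/(t^{r_i})$. Let $K\subset H$ be complex subspaces. Let $m_i\le r_i$ be maximal such that the projection of $H$ to $\mathcal A_i$ lies in $t^{m_i}\mathcal A_i$. Then $\dim H\le\sum_i(r_i-m_i)$. A generic $z\in H$ satisfies $z_i\mathcal A_i=t^{m_i}\mathcal A_i$ for all $i$.

Let $K_i$ be the projection to $\mathcal A_i$ of $K\cap(\mathcal A_1\oplus\dots\oplus\mathcal A_i)$. Then $\dim K=\sum_i\dim K_i$, and $\dim K_i=r_i-m_i-c_i$ for some $c_i\ge0$. Multiplication by $z_i^{j-1}$ has a kernel of dimension at most $(j-1)m_i$. Therefore
$$n_j(K,H)\ge\dim z^{j-1}K\ge\sum_i\dim z_i^{j-1}K_i\ge\sum_i(r_i-jm_i-c_i)_+.$$
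As $s\ge1$, it follows from (2) that
$$d+s\dim K+(s-1)\dim H-\kappa(K,H)\le E_\omega(s,k).$$
Equality holds for $H=\bigoplus_it^{m_i}\mathcal A_i$ and $K=\bigoplus_it^{m_i+c_i}\mathcal A_i$ when each pair $(m_i,c_i)$ is optimal in (2). If we use the same pair for conjugate roots, these ideals are defined over $\mathbb Q$. Now apply (15). ∎

**Proof of Theorem 1(a).** We approximate $\varphi$ by $\mathcal P^{(k)}$ on small cubes, in the manner of Pramanik and Seeger [PS]. As in [W2, W3], the prime is chosen according to the Wronskian.

Take $q=2s$. Let $p>k$ be prime, put $R_p=R\otimes\mathbb Z_p$, and let $\xi\in R$ satisfy $\nu=\nu(\xi)\neq0$. We claim that the hypothesis of Lemma 8 holds for $\mathbf F=\varphi$ and $\mathcal P=\mathcal P^{(k)}\otimes\mathbb Q_p$ whenever
$$a\ge v_p(\nu)+kn.\tag{16}$$

The matrix $(\varphi_j^{(l)}(\xi)/l!)$ has entries in $R$, and its determinant divides $W(\xi)$. By the Cayley–Hamilton theorem, $W(\xi)$ divides $\nu$ in $R$. So there are $c_{lj}\in R$ with
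$$\sum_jc_{lj}\bigl(\varphi_j(\xi+z)-\varphi_j(\xi)\bigr)\in\nu z^l+z^{k+1}R[z]\qquad(1\le l\le k).$$
Under (16), it follows that for every $y\in R$,
$$\nu^{-1}p^{-al}\sum_jc_{lj}\bigl(\varphi_j(\xi+p^ay)-\varphi_j(\xi)\bigr)\in y^l+p^{kn}R_p.\tag{17}$$
Let $P=\sum_l\lambda_l(y^l)\in p^{-kn}\Lambda$. Differentiating each homogeneous part at $y=1$, and using $p>k$, gives $\lambda_l(R_p)\subset p^{-kn}\mathbb Z_p$. Applying $\lambda_l$ to (17) and summing over $l$ proves the claim.

There is a constant $C_1$ such that $0<|\nu(x)|\le X^{C_1}$ on $\mathcal B(X)$. Fix $T$ distinct primes greater than $k$, where $T\ge C_1/\varepsilon$. For each $x\in\mathcal B(X)$, one of these primes satisfies $p^{v_p(\nu(x))}\le X^\varepsilon$. By the triangle inequality, we may assume that the same prime $p$ serves for the whole support of $\mathfrak a$.

Put $\gamma=E_\omega(s,k)-d$. By Theorem 2 and Lemma 9, we can fix $n\ge1$ with $D(n)^{2s}\le p^{n(\gamma+\varepsilon)}$. First split the sum into cubes of level $a_0=\lceil\varepsilon\log_pX\rceil+kn$ by the triangle inequality. This costs a factor at most $p^{da_0}\ll X^{d\varepsilon}$ in the norm.

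Every cube of level $a\ge a_0$ that meets the support of $\mathfrak a$ has a centre $\xi$ satisfying (16). So we may apply Lemma 8 repeatedly. After at most $1+n^{-1}\log_p(3X)$ steps, each cube contains at most one point of the box. The integral in (a) is therefore
$$\ll X^{2sd\varepsilon}X^{\gamma+\varepsilon}\sum_x|\mathfrak a_x|^{2s}.$$
Since $\varepsilon$ is arbitrary, this proves (a). ∎

**Lemma 10.** *If $1\le s\le k(k+1)/2$ and $k'\ge k$, then $E_r(s,k')=E_r(s,k)$.*

*Proof.* Clearly $E_r(s,k')\le E_r(s,k)$. Let $\psi(m,c)$ be the expression maximised in (2), and choose a maximiser with $m+c$ as large as possible. It suffices to show that $r\le(k+1)m+c$, for then all terms with $j>k$ vanish.

Suppose instead that $r-(k+1)m-c\ge1$. Then $m+c<r$. If $m\ge1$ or $r-c\ge2$, then $r-jm-c\ge2$ for all $j\le k$, and
$$\psi(m+1,c)-\psi(m,c)=1-2s+\sum_{j=1}^kj\min(j,\,r-jm-c)\ge k(k+1)-2s\ge0.$$
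Otherwise $(m,c)=(0,r-1)$, and $\psi(0,r)-\psi(0,r-1)=k(k+1)/2-s\ge0$. Both cases contradict the choice of $(m,c)$. ∎

**Proof of Theorem 1(b).** The leading form of $\nu$ is nonzero at some point of $(-1,1)^d$. So there is $c>0$ such that, for large $X$, the set $\mathcal B(X)$ contains all integer points of some box $\xi+[-cX,cX]^d$ with $\xi\in\mathbb Z^d$.

Let $k'=\max(k,\deg\varphi_1,\dots,\deg\varphi_k)$. If $\sum_{i\le s}(y_i^l-y_{s+i}^l)=0$ in $R$ for $1\le l\le k'$, then the points $x_i=\xi+y_i$ solve (1). By Corollary 3 and Lemma 9,
$$\Upsilon_s(X)\ge J_s(cX;\mathcal P^{(k')})\gg X^{E_\omega(s,k')}.$$
Under the hypotheses of (b), either $k'=k$ or Lemma 10 applies. In both cases $E_\omega(s,k')=E_\omega(s,k)$. ∎
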